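\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Curves on totally real tori]
{Holomorphic curves with boundary on totally real tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a totally real torus in $\C^2$ bounds a holomorphic
curve of finite area provided that its linking class is non-zero.
This applies to every torus of Maslov class zero. If the torus is
real analytic, the curve is a compact Riemann surface with boundary.
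Neither an energy bound nor a convexity condition is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{grom} proved that every closed Lagrangian submanifold of
$\C^n$ bounds a holomorphic disc. The local analysis behind this
theorem only requires the boundary condition to be totally real.
In particular, discs of bounded energy subconverge to a stable map,
see Frauenfelder--Zehmisch \cite{fz}. The Lagrangian condition is
needed for the energy bound itself. On a general totally real
submanifold the area of a disc is not controlled by its homotopy
class.

This difficulty is not merely technical. Alexander \cite{al96} showed
that Gromov's method still produces a disc with one singular boundary
point, possibly of infinite area. Later he found totally real tori in
$\C^2$ that bound no smooth holomorphic disc \cite{al99}. His tori do
bound annuli. Duval and Gayet \cite{dg} therefore posed the following
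question:
\begin{quote}
Does every totally real torus in $\C^2$ bound a compact Riemann
surface?
\end{quote}
They treated tori that lie unknotted in the unit sphere, where
pseudoconvexity permits filling by holomorphic discs. For other tori
there is the theorem of Duval--Sibony \cite{ds}: either the torus is
Lagrangian for some K\"ahler form, or it bounds a positive current.
Positive currents, however, need not be made of holomorphic curves,
let alone curves of finite area.

The aim of this article is an existence theorem whose only hypothesis
is topological. We replace holomorphic discs by solutions of the
Seiberg--Witten equations. In doing so we give up control of the
genus and gain a bound on the area.

\subsection{Formulation of the theorem}

Let $J$ and $\omega$ be the standard complex and symplectic structures
of $\C^2$. Let $L\subset\C^2$ be a smoothly embedded oriented torus
that is {\bf totally real}, i.e.\ nowhere tangent to a complex line.
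Identify $L$ with a flat torus and take a non-zero constant vector
field $v$ on it. The {\bf linking class}
\[
\sigma\in H^1(L;\Z)
\]
assigns to a loop in $L$ the linking number of $L$ with the push-off
of the loop in the direction $Jv$. It does not depend on the choices
and is invariant under isotopies through totally real embeddings, cf.\
\cite{ep,fie}.

A {\bf curve attached to} $L$ is a non-zero effective divisor $Z$ in
$\C^2\setminus L$ that is bounded and has finite area. In particular,
$Z\cup L$ is compact. We call $Z$ {\bf null-homologous} if
$\int_Z\psi=0$ for every closed $2$-form $\psi$ on $\C^2$ that
vanishes near $L$.

\begin{thm}\label{main}
Let $L\subset\C^2$ be a totally real torus with $\sigma\neq0$. Then
there is a null-homologous curve attached to $L$. If $L$ is real
analytic, there are a compact connected Riemann surface $S$ with
boundary and a non-constant holomorphic map
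$(S,\partial S)\to(\C^2,L)$ that is smooth up to the boundary.
\end{thm}

\begin{cor}\label{maslov}
The same holds for every totally real torus whose Maslov class is
divisible by $4$, in particular if the Maslov class vanishes.
\end{cor}

The example in \cite[Introduction]{dg}, which is modelled on
Alexander's, has Maslov class zero. So $S$ cannot in general be taken
to be a disc. The theorem also contains Luttinger's result
\cite{lut} that Lagrangian tori have $\sigma=0$, see
Section~\ref{sec:cons}.

Two parts of the question remain open. We say nothing about tori with
$\sigma=0$. And if $L$ is smooth but not real analytic, we do not show
that the curve has finite topological type.

\subsection{The method}

Taubes \cite{t94,t96} showed that, for a large perturbation, solutions
of the Seiberg--Witten equations on a symplectic manifold consist of
vortices of small width $s$ that concentrate along holomorphic curves.
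We form a fibre sum along $L$, as in \cite{gom}, but we change the
K\"ahler structure only in a tube whose cross-section has area of order
$s^2$. The resulting $2$-form is not closed, so the energy is not
topological. It is bounded nevertheless. The guiding idea is that such
a tube has room for only a bounded number of vortices, as in Bradlow's
inequality \cite{bra}.

If no curve is attached to $L$, all vortices stay near $L$. We show that
the number of such solutions is odd if $\sigma\neq0$. But the fibre sum
is a connected sum, and its Seiberg--Witten invariants vanish.

The geometry is set up in Section~\ref{sec:double} and the analysis in
Section~\ref{sec:vort}. The theorem is proved in
Section~\ref{sec:escape}.

\section{Double and pinch}\label{sec:double}

\subsection{The K\"ahler angle}

By uniformisation we can write $L=\R^2/\Gamma$ with induced metric
$f_0^2|\rmd x|^2$. Put $e_i=f_0^{-1}\partial_{x_i}$ and
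$\rmd x_{12}=\rmd x_1\wedge\rmd x_2$. Because $L$ is totally real,
there are a smooth function $\theta_0\colon L\to(0,\pi)$ and an
orthonormal normal frame $e_3,e_4$ with
\[
Je_1=\cos\theta_0\,e_2+\sin\theta_0\,e_3,\qquad
Je_2=-\cos\theta_0\,e_1-\sin\theta_0\,e_4.
\]
We use the tubular coordinates $(x,y)\mapsto x+y_1e_3+y_2e_4$. Up to
errors $O(|y|)$ the Euclidean metric is $f_0^2|\rmd x|^2+|\rmd y|^2$
and $\omega$ is
\begin{equation}\label{angle}
\cos\theta_0\big(f_0^2\,\rmd x_{12}+\rmd y_1\wedge\rmd y_2\big)
+f_0\sin\theta_0\big(\rmd x_1\wedge\rmd y_1+\rmd y_2\wedge\rmd x_2\big).
\end{equation}
The number $\delta>0$ will be so small that the coordinates are
defined, and $|y|^2$ is strictly plurisubharmonic, for
$|y|\leq3\delta$.

\subsection{The double}\label{subsec:double}

Let $X$ be the quotient of $\C^2$ by a lattice so large that a ball $B$
containing the $3\delta$-neighbourhood of $L$ embeds into $X$. No
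constant in this section depends on the lattice. Consider
\[
L\times[-1-3\delta,1+3\delta]\times\R/2\pi\Z
\]
with coordinates $(x,u,\varphi)$, the function $t=|u|-1$, and the
involution
\[
\iota(x,u,\varphi)=(-x,-u,-\varphi).
\]
Glue the part $\{u>1\}$ to a copy of $X\setminus L$ by
$y_1+\rmi y_2=t\rme^{\rmi\varphi}$. Glue the part $\{u<-1\}$ to a
second copy by the composition of $\iota$ with the same map. The result
is a closed oriented $4$-manifold $M$, to which $\iota$ extends as an
orientation preserving involution. We write $U_a=\{t<a\}$.

The two copies of $\partial B$ exhibit $M$ as a connected sum
\begin{equation}\label{sum}
M=T^4\#N\#T^4.
\end{equation}

Represent $\sigma$ by a $1$-form with constant coefficients and put
\[
\ell=\rmd\varphi+2\pi\sigma.
\]
We fix the sign of linking numbers so that the $\varphi$-circle links
$L$ once. On the $3$-tori $\{u=\mathrm{const}\}$ in the first copy,
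$\ell/2\pi$ is then the linking number with $L$. In the second copy
the linking number is $\iota^*\ell/2\pi=-\ell/2\pi$. This is the
reason for the sign in front of $x$ in the definition of $\iota$.

\subsection{A path of structures}

For a $2$-covector $\tau$ on a Euclidean $4$-space, let $\|\tau\|$ be
the minimum of $\sum|\tau_i|$ over all representations
$\tau=\sum\tau_i$ with decomposable $\tau_i$. This is a norm.

\begin{prop}\label{path}
Assume $\sigma\neq0$. There are positive constants
$c,\delta,\varepsilon_0,C_0$ and a smooth family, $p\in(0,1]$, of almost
Hermitian structures $(g_p,J_p,\omega_p)$ on $M$ and closed $2$-forms
$\Omega_p$ on $U_{3\delta}$ with the following properties, where norms
are taken with respect to $g_p$.
\begin{itemize}
\item[(i)] The structure is the flat K\"ahler structure outside
$U_{3\delta/4}$.
\item[(ii)] $|\nabla J_p|\leq C_0/p$ and
$|\mathrm{Riem}(g_p)|\leq C_0/p^2$.
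\item[(iii)] For $p\leq\varepsilon_0$ the structure is the flat
K\"ahler structure outside a set $T_p\subset U_{C_0p}$ of volume at
most $C_0p^2$. There is a closed $2$-form $\hat\omega_p$ on $M$ with
$|\hat\omega_p|\leq C_0$ that equals $\omega_p$ outside $T_p$.
\item[(iv)] $\|\omega_p-\Omega_p\|\leq1-c/2$ on $U_{3\delta}$.
\item[(v)] The number $I_p=\int_{\{u=0\}}\ell\wedge\Omega_p$ satisfies
$|I_p|\leq C_0$ and $I_1=0$.
\end{itemize}
\end{prop}

The proof occupies the rest of the section. All objects will be
$\iota$-invariant, so we describe them for $u\geq0$. We choose in turn
a small $c$, numbers $\eta,\delta\ll c$, a large $K$, and
$\varepsilon_0$ with $4K^2\varepsilon_0<\delta$.

\subsection{A thin neck}

Let $p=\varepsilon\leq\varepsilon_0$. Choose a positive function
$\rho(t)$, depending smoothly on $\varepsilon$, with $\rho=t$ for
$t\geq\varepsilon$, with $\rho=\varepsilon^2$ for $t\leq-1/2$, and with
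\[
|\rho'|\leq C\rho/\varepsilon,\qquad
|\rho''|\leq C\rho/\varepsilon^2,\qquad
\int_{-1}^{\varepsilon}\rho\,\rmd t\leq C\varepsilon^2.
\]
For $-1/4\leq t\leq0$ one can take
$\rho=\varepsilon\rme^{t/\varepsilon}+\varepsilon^2$. Next choose
functions $f,\theta$ of $x$ and $t/\varepsilon$ such that:
\begin{itemize}
\item $(f,\theta)=(1,0)$ for $t\leq\varepsilon$.
\item For $\varepsilon\leq t\leq K\varepsilon$ we have $f=1$, and
$\theta$ is independent of $x$ and non-decreasing from $0$ to $\pi/4$.
\item For $K\varepsilon\leq t\leq K^2\varepsilon$ the pair $(f,\theta)$
is a convex combination of $(1,\pi/4)$ and $(f_0,\theta_0)$, with
coefficients depending on $t/\varepsilon$ only.
\item $(f,\theta)=(f_0,\theta_0)$ for $t\geq K^2\varepsilon$.
\end{itemize}
For $K$ large we can arrange $|t\,\partial_t(f\sin\theta)|\leq\eta$.
The metric $f^2|\rmd x|^2+\rmd u^2+\rho^2\rmd\varphi^2$ and the form
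\begin{equation}\label{model}
\cos\theta\big(f^2\rmd x_{12}+\rho\,\rmd u\wedge\rmd\varphi\big)
+f\sin\theta\big(\rmd x_1\wedge\rmd y_1+\rmd y_2\wedge\rmd x_2\big)
\end{equation}
constitute an almost Hermitian structure. By \eqref{angle} it differs
from the flat one by $O(t)$ for $t\geq K^2\varepsilon$. We define
$(g_p,J_p,\omega_p)$ by interpolating between the two on
$K^2\varepsilon\leq t\leq2K^2\varepsilon$ with a cut off function of
$t/\varepsilon$. Then (i) and (ii) hold, and
$T_p=U_{2K^2\varepsilon}$ has volume $O(\varepsilon^2)$.

To obtain $\hat\omega_p$, pull $\omega$ back by
$(x,u,\varphi)\mapsto(x,\hat t\rme^{\rmi\varphi})$. Here $\hat t(t)$
has bounded derivative, vanishes for $t\leq\varepsilon$, and equals $t$
for $t\geq2\varepsilon$. For $t\leq\varepsilon$ the pull-back is the
exact form $\omega|_L=\rmd\vartheta$. On $0\leq u\leq1$ replace it by
$\rmd(\chi\vartheta)$, where $\chi(u)$ is a fixed function equal to $0$
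near $0$ and to $1$ near $1$. This proves (iii).

\subsection{Local symplectic form}

Put
\[
\lambda=f\sin\theta\,(y_2\rmd x_2-y_1\rmd x_1)+P\,\rmd\varphi,
\qquad P=\int_0^u\rho\cos\theta\,\rmd u,
\]
and $\Omega_p=c\,\rmd x_{12}+\rmd\lambda$. The $x$-derivative of $P$
vanishes for $t\leq K\varepsilon$ and is $O(t^2)$ elsewhere.
Comparing with \eqref{model} we find
\begin{equation}\label{diff}
\omega_p-\rmd\lambda=f^2\cos\theta\,\rmd x_{12}+O(\eta+\delta).
\end{equation}
The implied constant depends on $L$ only. Hence
\[
\|\omega_p-\Omega_p\|\leq|\cos\theta-c/f^2|+O(\eta+\delta).
\]
For $t\leq K\varepsilon$ the first term is at most $1-c$. For
$t\geq K\varepsilon$ we have $|\cos\theta|\leq m$ with a constant $m<1$
that depends on $L$ only, so that
\begin{equation}\label{margin}
\|\omega_p-\Omega_p\|\leq m+O(c)\quad\text{for }t\geq K\varepsilon.
\end{equation}
This proves (iv) for $p\leq\varepsilon_0$. In this range $I_p$ is
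constant.

\subsection{Using the linking class}

Now fix $\varepsilon=\varepsilon_0$, and let $\rmd V$ be the volume
form of $g_{\varepsilon_0}$. For $t\leq K\varepsilon$ a direct
computation with $b=\sin\theta$ gives
\[
(\rmd\lambda)^2=2b(b+tb')\,\rmd V\geq0,\qquad
\rmd x_{12}\wedge\rmd\lambda=\cos\theta\,\rmd V>0.
\]
For $t\geq K\varepsilon$ equation \eqref{diff} gives
$(\rmd\lambda)^2\geq(1-m^2)\rmd V$. Therefore
$c'\rmd x_{12}+\rmd\lambda$ is symplectic for all $c'\in(0,c]$.

As $\sigma\neq0$, there is a constant $1$-form $\gamma$ on $L$ with
$2\pi\sigma\wedge\gamma=\rmd x_{12}$. Set
\[
\tau_r=\rmd x_{12}+r\,\rmd\varphi\wedge\gamma,\qquad r\in[0,1],
\]
so that $\tau_1=\ell\wedge\gamma$. At a zero of $(\rmd\lambda)^2$ we
have $b=b'=0$. There $\rmd\lambda=\rho\,\rmd u\wedge\rmd\varphi$ and
$\tau_r\wedge\rmd\lambda=\rmd V$. By compactness,
$c_1\tau_r+\rmd\lambda$ is symplectic for all $r$ if $c_1>0$ is
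sufficiently small.

As $p$ runs from $\varepsilon_0$ to $1$, define
$\Omega_p=c'\tau_r+\rmd\lambda$ by first lowering $c'$ from $c$ to
$c_1$ with $r=0$ and then raising $r$ to $1$. Since
$\ell\wedge\tau_1=0$, property (v) holds.

It remains to carry the almost Hermitian structure along. Let $\chi(t)$
be a cut off function equal to $1$ for $t\leq\delta/2$ and to $0$ for
$t\geq3\delta/4$. Put
\[
\Omega_p'=\Omega_{\varepsilon_0}
+\chi\cdot(\Omega_p-\Omega_{\varepsilon_0}).
\]
On $\{t\geq\delta/2\}$ the path $\Omega_p$ has pointwise length $O(c)$
if $c_1$ is small, and $\Omega_{\varepsilon_0}$ is non-degenerate with
bounds that depend on $L$ only. So all $\Omega_p'$ are non-degenerate.
Solving a linear differential equation in each tangent space, we find
automorphisms $G_p$ of $TM$ with
$G_p^*\Omega_{\varepsilon_0}=\Omega_p'$. They equal the identity for
$p=\varepsilon_0$ and outside $U_{3\delta/4}$, and they are
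$O(c)$-close to it on $\{t\geq\delta/2\}$. Define
\[
(g_p,\omega_p)=G_p^*(g_{\varepsilon_0},\omega_{\varepsilon_0}).
\]
Then the $g_p$-norm $\|\omega_p-\Omega_p'\|$ does not depend on $p$.
This gives (iv) for $t\leq\delta/2$. For $t\geq\delta/2$ we get
$\|\omega_p-\Omega_p\|\leq m+O(c)$ from \eqref{margin}, and (iv)
follows since $c$ is small. Property (i) is clear. Property (ii) holds
on the compact interval $[\varepsilon_0,1]$ after enlarging $C_0$.
A reparametrisation near the corners makes the path smooth.
This proves Proposition~\ref{path}.\qed

\section{Vortices}\label{sec:vort}

\subsection{The equations}\label{subsec:eq}

Let $(g,J,\omega)$ be an almost Hermitian structure on $M$, and let
$s>0$. A {\bf configuration} consists of a real $1$-form $A$, a complex
function $\alpha$, and a $(0,2)$-form $\beta$. We write $F=\rmd A$,
couple all derivatives of $\alpha$ and $\beta$ to the connection
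$\rmd-\rmi A$, and define $\Lambda$ by
$\tau\wedge\omega=(\Lambda\tau)\rmd V$. A {\bf solution} is a zero of
\begin{align*}
Q_1&=\db_A\alpha+\db_A^*\beta,\\
Q_2&=s\Lambda F-\tfrac1{2s}\big(1-|\alpha|^2+|\beta|^2\big),\\
Q_3&=-\rmi sF^{0,2}-\tfrac1{2s}\bar\alpha\beta.
\end{align*}
The {\bf vacuum} $(0,1,0)$ is a solution.

After rescaling the spinor $(\alpha,\beta)$ these are the
Seiberg--Witten equations for the canonical spin$^c$ structure of $J$,
perturbed by a self-dual $2$-form and by a term of order zero in the
Dirac operator. The latter term does not affect the standard theory
\cite{mor,nic}, since its contribution to the Weitzenb\"ock formula is
absorbed by the gradient term and the quartic term. So the following
facts are available.

The space of gauge classes of solutions is compact, also over a compact
path of structures, and has expected dimension zero. An open and closed
subset that consists of irreducible solutions has a {\bf count} in
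$\Z/2$, defined by a small perturbation. The count is constant along an
open and closed set of irreducible solutions in the parametrised space.
If all solutions are irreducible, the total count is the
Seiberg--Witten invariant modulo $2$. This invariant vanishes for a
connected sum of two manifolds with $b^+>0$, see \cite{wit} and
\cite[Section 4.6]{nic}. By \eqref{sum} it vanishes for $M$.

\subsection{Energy inequality}

The {\bf energy} of a configuration is $E=\int_Me\,\rmd V$, where
\[
e=|\nabla\alpha|^2+s^2|F|^2+\frac{(1-|\alpha|^2)^2}{4s^2}
+|\nabla\beta|^2+\frac{|\beta|^2}{2s^2}.
\]
With $j=\im(\bar\alpha\nabla\alpha)$ the {\bf vorticity} is
\[
\Theta=\rmd(A+j)
=\im\big(\overline{\nabla\alpha}\wedge\nabla\alpha\big)
+(1-|\alpha|^2)F.
\]
For orthonormal vectors $v,w$ the Cauchy--Schwarz inequality yields
Bogomolny's inequality $|\Theta(v,w)|\leq e$, cf.\ \cite{jt,pps}.
Consequently, every $2$-form $\tau$ satisfies
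\begin{equation}\label{bog}
|\Theta\wedge\tau|\leq e\,\|\tau\|.
\end{equation}
It will matter that the constant in \eqref{bog} is $1$.

\begin{lem}\label{energy}
Assume that $|\nabla J|\leq\kappa/s$ and
$|\mathrm{Riem}|\leq\kappa/s^2$ with $\kappa\leq1$. Then every
configuration satisfies, with a universal constant $C$,
\[
(1-C\kappa)E\leq\int_M\Theta\wedge\omega
+\int_M\big(2|Q_1|^2+Q_2^2+4|Q_3|^2\big).
\]
\end{lem}

\begin{proof}
Let $e_0$ be the sum of the first three terms of $e$. We have
\begin{align*}
|\nabla\alpha|^2&=2|\db_A\alpha|^2
+\Lambda\im\big(\overline{\nabla\alpha}\wedge\nabla\alpha\big),\\
|F|^2&=(\Lambda F)^2+4|F^{0,2}|^2-*(F\wedge F).
\end{align*}
Because $F$ is exact, these pointwise identities give
\begin{equation}\label{first}
\int(e_0-\Lambda\Theta)=\int2|\db_A\alpha|^2
+\Big(s\Lambda F-\frac{1-|\alpha|^2}{2s}\Big)^2+4s^2|F^{0,2}|^2.
\end{equation}
Next, $\db_A^2\alpha=-\rmi F^{0,2}\alpha+O(|\nabla J||\nabla\alpha|)$.
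Integration by parts shows that $2\int|\db_A^*\beta|^2$ equals
$\int|\nabla\beta|^2+\Lambda F|\beta|^2$, up to the integral of
\[
O\big(|\nabla J||\beta||\nabla\beta|
+(|\nabla J|^2+|\mathrm{Riem}|)|\beta|^2\big).
\]
Therefore
\[
\int2|Q_1|^2=\int2|\db_A\alpha|^2+|\nabla\beta|^2+\Lambda F|\beta|^2
+4\re\langle-\rmi F^{0,2}\alpha,\beta\rangle\;+\;O(\kappa E).
\]
The two terms containing $F$ cancel against the mixed terms of $Q_2^2$
and $4|Q_3|^2$. With \eqref{first} we obtain
\[
\int2|Q_1|^2+Q_2^2+4|Q_3|^2
=\int\Big(e-\Lambda\Theta
+\frac{2|\alpha|^2|\beta|^2+|\beta|^4}{4s^2}\Big)+O(\kappa E).
\qedhere
\]
\end{proof}

Where $\alpha\neq0$ we put $\xi=(1-|\alpha|^{-2})j$. Then
\begin{equation}\label{xi}
A+j-\xi=\rmd\arg\alpha,\qquad\Theta=\rmd\xi,\qquad
|\xi|\leq2se\ \text{ where }|\alpha|\geq1/2.
\end{equation}

\begin{lem}\label{vac}
If $\kappa$ in Lemma~\ref{energy} is smaller than a universal
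constant, then the vacuum is a regular solution.
\end{lem}

\begin{proof}
Let $(A_1,\alpha_1,\beta_1)$ solve the linearised equations, and consider
the configuration $(rA_1,1+r\alpha_1,r\beta_1)$ for small $r$. It has
$Q_i=O(r^2)$. By \eqref{xi} and Stokes's theorem,
$|\int\Theta\wedge\omega|\leq C\kappa E$. So Lemma~\ref{energy} gives
$E=O(r^4)$. Thus $\beta_1=0$, $\re\alpha_1=0$, and
$\rmd\alpha_1=\rmi A_1$, which describes an infinitesimal gauge
transformation. Since the index is zero, the claim follows.
\end{proof}

\subsection{Convergence to a curve}

We need a local version of Taubes's convergence theorem \cite{t96},
but only for the flat structure. There it has a short proof.

\begin{lem}\label{conv}
Let $W\subset X$ be open. Consider solutions for the flat K\"ahler
structure, with parameters $s\to0$ and energy at most $E_0$, that are
defined on an exhausting sequence of open subsets of $W$. Then there is
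an effective divisor $Z$ in $W$, possibly zero, such that along a
subsequence:
\begin{itemize}
\item $F/2\pi$ converges to $Z$ as a current, and the area of $Z$ is at
most $E_0/\pi$.
\item Every point of $Z$ is a limit of points at which $\alpha$ tends
to $0$.
\item $|\alpha|\to1$ locally uniformly on $W\setminus Z$.
\end{itemize}
\end{lem}

\begin{proof}
We work on a ball, which we shrink finitely many times. We write
$\Delta=\sum\partial_i^2$.

{\bf Step 1.} Applying $\db_A^*$ and $\db_A$ to $Q_1=0$ and using the
other two equations gives
\begin{align}
\Delta|\alpha|^2&=2|\nabla\alpha|^2
-s^{-2}\big(1-|\alpha|^2-|\beta|^2\big)|\alpha|^2,\label{lapa}\\
\Delta|\beta|^2&=2|\nabla\beta|^2
+s^{-2}\big(1+|\alpha|^2+|\beta|^2\big)|\beta|^2.\notag
\end{align}
So both $v=|\beta|^2$ and $v=\max(|\alpha|^2-1,0)$ satisfy
$s^2\Delta v\geq v+v^2$ weakly. On a ball of radius $d$, comparison with
$Cs^2d^2(d^2-|z|^2)^{-2}$ bounds $v$ in the interior. Comparison with a
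multiple of $\sum\cosh(x_i/s)$, where the $x_i$ are the four real
coordinates, then gives $v=O(\rme^{-a/s})$ for some $a>0$.

In a Coulomb gauge $\|A\|_{W^{1,2}}\leq C\|F\|_{L^2}\leq C/s$. Moreover,
$F^+=O(s^{-2})$ pointwise. By elliptic bootstrapping each $C^k$-norm of
$(A,\alpha,\beta)$ is bounded by a power of $1/s$. Call a quantity
{\bf negligible} if each of its $C^k$-norms is $O(\rme^{-a/s})$ for some
$a>0$. By interpolation $\beta$ is negligible, and hence so are
$F^{0,2}$ and $\db_A\alpha$. Solving a $\db$-equation, we change $A$ by a
negligible amount to a real form $A'$ such that $F'=\rmd A'$ has type
$(1,1)$. Now $\db_{A'}$ defines a Hermitian holomorphic line bundle
with Chern form $F'/2\pi$.

{\bf Step 2.} Up to negligible terms,
\[
s^2\Delta F'=2s^2\,\rmi\partial\db\Lambda F'
=-\rmi\partial\db|\alpha|^2
=|\alpha|^2F'-\rmi\,\partial_A\alpha\wedge\overline{\partial_A\alpha}.
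\]
So for a constant vector $w$ the negative part of $F'(w,Jw)$ is
subharmonic up to a negligible error. The mean value inequality and
$\|F'\|_{L^2}\leq C/s$ imply
\[
F'\geq-(C/s)\,\omega.
\]
Multiplying the Hermitian metric by $\rme^{-C|z|^2/s}$ therefore makes
the curvature non-negative. On a ball of radius $d$, H\"ormander's
estimate \cite[Theorem 4.4.2]{hor} provides a solution of
$\db_{A'}\alpha''=\db_{A'}\alpha$ with
\[
\|\alpha''\|_{L^2}\leq C\rme^{Cd^2/s}\,\|\db_{A'}\alpha\|_{L^2}.
\]
For $d$ small, independently of $s$, the right hand side is
exponentially small. By elliptic estimates $\alpha''$ is negligible.
Let $Z_s$ be the divisor of the holomorphic section
$\alpha-\alpha''$, and put $h=\log|\alpha-\alpha''|^2$. The
Poincar\'e--Lelong formula reads
\begin{equation}\label{pl}
\rmi\partial\db h=2\pi Z_s-F'.
\end{equation}

{\bf Step 3.} Up to negligible terms we have $\Lambda F'\geq0$ and, by
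\eqref{lapa},
\[
\Lambda F'=|\nabla\alpha|^2+\frac{(1-|\alpha|^2)^2}{2s^2}
+\tfrac12\Delta\big(1-|\alpha|^2\big).
\]
The energy bound shows that $1-|\alpha|^2\to0$ in $L^2$. Hence
\begin{equation}\label{mass}
\int\chi\,\Lambda F'\leq2\int\chi e+o(1)
\end{equation}
for every test function $\chi\geq0$.

In particular, the measures $\Lambda F'$ have locally bounded mass, so
their local Newton potentials are precompact in $L^1$. By \eqref{pl} the
function $h$ differs from a subharmonic function by such a potential.
It is bounded above and tends to $0$ in measure. The compactness theorem
for subharmonic functions yields $h\to0$ in $L^1_{\mathrm{loc}}$.

Thus $2\pi Z_s-F\to0$ as currents, and the areas of the $Z_s$ are locally
bounded. By Bishop's theorem a subsequence of $Z_s$ converges to an
effective divisor $Z$, both as currents and as sets, see
\cite[\S\S15--16]{chi}. On a ball whose closure misses $Z$ we eventually
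have $\Delta(-h)=2\Lambda F'$. The mean value inequality gives
$-h\leq o(1)$ on smaller balls, so that $|\alpha|\to1$ uniformly there.

Finally, we cover $W$ by countably many balls and take a diagonal
subsequence. The local divisors agree on overlaps, because each is the
limit of $F/2\pi$. The area bound follows from \eqref{mass} with a
partition of unity.
\end{proof}

\section{Vortices escape}\label{sec:escape}

In this section we prove Theorem~\ref{main}.

\subsection{Convention}

We fix $\kappa\ll c$ and a number $R\geq1$ with $C_0/R\leq\kappa$. For
small $s$ we consider the structures of Proposition~\ref{path} with
\[
p\in[Rs,1].
\]
By (ii), Lemmata~\ref{energy} and \ref{vac} apply to all of them.

\subsection{The area bound}

\begin{lem}\label{bound}
There is a constant $E_0$, independent of $s$ and of the lattice, such
that every solution for $p=Rs$ has energy at most $E_0$.
\end{lem}

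\begin{proof}
The form $F$ is exact and $\hat\omega_p$ is closed. So
Lemma~\ref{energy} gives
\[
\tfrac12E\leq\int\Theta\wedge\omega_p
=\int F\wedge(\omega_p-\hat\omega_p)+\int j\wedge\rmd\omega_p.
\]
Both integrands on the right are supported in $T_p$. By (iii) the
first integral is at most
\[
Cp\,\|F\|_{L^2}\leq Cp\,\sqrt E/s=CR\sqrt E.
\]
For the second we note that
\[
\int_{T_p}|\alpha|^2
\leq C_0p^2+\sqrt{C_0}\,p\,\big\|1-|\alpha|^2\big\|_{L^2}
\leq Cp^2\big(1+\sqrt E\big).
\]
As $|\rmd\omega_p|\leq C/p$ and $|j|\leq|\alpha||\nabla\alpha|$, the
second integral is at most $C\sqrt E\,(1+E^{1/4})$. Altogether
$E\leq CR\sqrt E+CE^{3/4}$.
\end{proof}

We now fix the lattice so large that the ball $B$ can be taken to
contain the $(3\delta+\sqrt{E_0})$-neighbourhood of $L$, and that the
injectivity radius of $X$ exceeds $\sqrt{E_0}$.

\subsection{Trapped solutions}

We call a solution {\bf trapped} if $|\alpha|>1/2$ on
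$M\setminus U_\delta$, and {\bf weakly trapped} if $|\alpha|\geq1/2$
there. Such solutions are irreducible.

The group $H^1(B\setminus L;\Z)$ is generated by the linking number.
By Section~\ref{subsec:double}, for a weakly trapped solution the
restriction of $\rmd\arg\alpha$ to $\{u=\pm(1+2\delta)\}$ is therefore
cohomologous to $n_\pm\ell$ with integers $n_\pm$. We call
\[
n=n_+-n_-
\]
the {\bf degree} of the solution. It is gauge invariant and locally
constant.

\begin{lem}\label{deg}
For $s$ small, every weakly trapped solution of degree $n$ satisfies
\[
E\leq\frac4c\,|nI_p|.
\]
For $p=Rs$ we have $|n|\leq n_0$, where $n_0$ is independent of $s$.
\end{lem}

\begin{proof}
Let $\zeta(t)$ be a cut off function that equals $1$ near
$\overline U_\delta$ and has compact support in $U_{2\delta}$. By
\eqref{xi} the form
\[
\Theta_\zeta=\Theta-\rmd\big((1-\zeta)\xi\big)
=\zeta\Theta+\rmd\zeta\wedge\xi
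\]
is supported in $U_{2\delta}$. Its primitive $A+j-(1-\zeta)\xi$ equals
$\rmd\arg\alpha$ on $\partial U_{2\delta}$. For every closed $2$-form
$\Omega$ on $U_{3\delta}$, Stokes's theorem gives
\begin{equation}\label{stokes}
\int\Theta_\zeta\wedge\Omega=\pm\,n\int_{\{u=0\}}\ell\wedge\Omega.
\end{equation}
We combine Lemma~\ref{energy} with the bounds $|\xi|\leq2se$ and
$|\rmd\omega_p|\leq C\kappa/s$, and then use \eqref{bog} and (iv):
\begin{align*}
(1-C\kappa)E
&\leq\int\Theta_\zeta\wedge\omega_p+C\kappa E\\
&\leq|nI_p|+\int\zeta\,\Theta\wedge(\omega_p-\Omega_p)
+C(\kappa+s/\delta)E\\
&\leq|nI_p|+(1-c/2)E+C(\kappa+s/\delta)E.
\end{align*}
The constant $C$ is universal, so the first claim follows from
$\kappa\ll c$. For the second take $\Omega=\rmd x_{12}$ in
\eqref{stokes}. This gives $|n|\leq C'E$, and $E\leq E_0$ by
Lemma~\ref{bound}.
\end{proof}

\begin{lem}\label{gap}
For $s$ small and all $p\in[Rs,1]$, every weakly trapped solution of
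degree $|n|\leq n_0$ is trapped.
\end{lem}

\begin{proof}
Take a sequence of such solutions with $s\to0$. Their energies are
bounded by Lemma~\ref{deg} and (v). By (i), Lemma~\ref{conv} applies on
both components of $M\setminus\overline U_{3\delta/4}$. The limit $Z$
lies in $\{t\leq\delta\}$, because $|\alpha|\geq1/2$ elsewhere. The
strictly plurisubharmonic function $t^2$ has no local maximum on a
holomorphic curve. So $Z$ does not meet $\{t=\delta\}$. Hence
$|\alpha|\to1$ uniformly on $M\setminus U_\delta$ along a subsequence,
and the lemma follows.
\end{proof}

\subsection{The count}

\begin{prop}\label{escape}
For every sufficiently small $s$ there is a solution for $p=Rs$ that is
not trapped.
\end{prop}

\begin{proof}
For $|n|\leq n_0$ consider the trapped solutions of degree $n$ inside
the parametrised solution space over $[Rs,1]$. They form an open
subset, which is closed by Lemma~\ref{gap}. So their count $N_n\in\Z/2$
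does not depend on $p$.

For $p=1$ we have $I_1=0$. By Lemma~\ref{deg} a trapped solution then
has energy zero, so it is gauge equivalent to the vacuum. With
Lemma~\ref{vac} we get $N_0=1$, and $N_n=0$ for $n\neq0$.

Suppose that all solutions for $p=Rs$ are trapped. Their degrees satisfy
$|n|\leq n_0$. The Seiberg--Witten invariant of $M$ is then
$\sum N_n=1$ modulo $2$. This contradicts its vanishing, see
Section~\ref{subsec:eq}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Take solutions as in Proposition~\ref{escape} with $s\to0$. By (iii) and
Lemma~\ref{bound}, we can apply Lemma~\ref{conv} on both copies of
$X\setminus L$. The functions $|\alpha|$ do not converge to $1$
uniformly on $M\setminus U_\delta$. So on one of the copies the limit
divisor $Z$ is non-zero. Its area is at most $E_0/\pi$.

A curve through the centre of a ball of radius $d$, and closed in that
ball, has area at least $\pi d^2$. Hence $Z$ lies within distance
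$\sqrt{E_0}/\pi$ of $L$. So $Z$ is relatively compact in $B$, and we can
regard it as a curve in $\C^2$ attached to $L$.

Let $\psi$ be a closed $2$-form on $\C^2$ that vanishes near $L$. It is
exact near the sphere $\partial B$. Without changing it near $Z\cup L$
we can therefore give it compact support in $B$. As $F$ is exact,
\[
2\pi\int_Z\psi=\lim\int F\wedge\psi=0.
\]
Thus $Z$ is null-homologous.

Now let $L$ be real analytic. Then $L$ is the fixed point set of an
antiholomorphic involution $\tau$ of a neighbourhood $W$. Alexander's
reflection theorem \cite{al71} says that a purely $1$-dimensional
analytic subset of $W\setminus L$ that is invariant under $\tau$ has
analytic closure in $W$. We apply it to $(Z\cap W)\cup\tau(Z\cap W)$
and denote the normalisation of the closure by $V$.

The involution lifts to $V$. The preimage of $L$ in $V$ consists of
finitely many circles of fixed points and a finite set. The
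normalisation of $Z\cap W$ is a union of components of the complement of
this preimage. Adding the adjacent points and boundary circles
compactifies the normalisation of $Z$ to a Riemann surface with
boundary. The map to $\C^2$ extends analytically to the boundary and
sends it to $L$. By the maximum principle each component has non-empty
boundary, and any component can serve as $S$.\qed

\section{Consequences}\label{sec:cons}

\subsection{The Maslov class}

The Maslov class $\mu$ is twice the class of the map
$\det_\C(e_1,e_2)\colon L\to\C^*$. Corollary~\ref{maslov} follows from
a known parity relation between $\mu$ and $\sigma$, cf.\
\cite{ep,fie}. We recall the argument.

Suppose that $\sigma=0$. Then $(e_3,e_4)$ is homotopic to the normal
framing given by a compact oriented hypersurface with boundary $L$. So
it induces a bounding spin structure on $L$. Suppose in addition that
$\mu$ is divisible by $4$. The frame $(e_1,e_2,e_3,e_4)$ is homotopic to
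$(e_1,e_2,Je_1,-Je_2)$, and $\pi_1\mathrm U(2)\to\pi_1\mathrm{SO}(4)$ is
reduction modulo $2$. Hence this frame lifts to $\mathrm{Spin}(4)$. The
induced spin structure is therefore that of the Lie group framing of the
torus, which does not bound. This contradiction proves the corollary.

\subsection{Rational hulls}

A null-homologous curve $Z$ attached to $L$ lies in the rational hull of
$L$. Indeed, let $q$ be a polynomial without zeros on $L$. Let $\psi$ be
the pull-back under $q$ of a non-negative area form on $\C$ that is
positive at $0$ and supported close to $0$. If $q$ vanishes somewhere on
$Z$, then $\int_Z\psi=0$ forces it to vanish on a whole component. That
component is a compact curve in $\C^2$, which is impossible. So the
rational hull of every totally real torus with $\sigma\neq0$ contains an
attached curve of finite area.

\subsection{Luttinger's theorem}

Let $L$ be Lagrangian. Near $L$ the form $\omega$ has a primitive
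$\lambda_0=O(|y|)$. Let $\chi$ be a compactly supported function equal
to $1$ near $0$. The closed forms
$\omega-\rmd\big(\chi(|y|/r)\lambda_0\big)$ vanish near $L$, are
uniformly bounded, and converge to $\omega$ off $L$ as $r\to0$. By
dominated convergence a null-homologous curve attached to $L$ would have
area zero. Theorem~\ref{main} therefore gives $\sigma=0$, which is the
theorem of \cite{lut}. Whenever the linking class obstructs a totally
real torus from being Lagrangian, the obstruction is realised by a
holomorphic curve.

\begin{thebibliography}{99}

\bibitem{al71} H.~Alexander, Continuing $1$-dimensional subvarieties,
Math. Ann. 191 (1971), 143--144.

\bibitem{al96} H.~Alexander, Gromov's method and Bennequin's problem,
Invent. Math. 125 (1996), 135--148.

\bibitem{al99} H.~Alexander, Disks with boundaries in totally real and
Lagrangian manifolds, Duke Math. J. 100 (1999), 131--138.

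\bibitem{bra} S.~B.~Bradlow, Vortices in holomorphic line bundles over
closed K\"ahler manifolds, Comm. Math. Phys. 135 (1990), 1--17.

\bibitem{chi} E.~M.~Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.

\bibitem{dg} J.~Duval and D.~Gayet, Riemann surfaces and totally real
tori, Comment. Math. Helv. 89 (2014), 299--312; arXiv:0910.2139.

\bibitem{ds} J.~Duval and N.~Sibony, Polynomial convexity, rational
convexity, and currents, Duke Math. J. 79 (1995), 487--513.

\bibitem{ep} Ya.~Eliashberg and L.~Polterovich, New applications of
Luttinger's surgery, Comment. Math. Helv. 69 (1994), 512--522.

\bibitem{fie} T.~Fiedler, Totally real embeddings of the torus into
$\C^2$, Ann. Global Anal. Geom. 5 (1987), 117--121.

\bibitem{fz} U.~Frauenfelder and K.~Zehmisch, Gromov compactness for
holomorphic discs with totally real boundary conditions,
J. Fixed Point Theory Appl. 17 (2015), 521--540; arXiv:1403.6139.

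\bibitem{gom} R.~E.~Gompf, A new construction of symplectic manifolds,
Ann. of Math. 142 (1995), 527--595.

\bibitem{grom} M.~Gromov, Pseudoholomorphic curves in symplectic
manifolds, Invent. Math. 82 (1985), 307--347.

\bibitem{hor} L.~H\"ormander, \emph{An Introduction to Complex Analysis
in Several Variables}, third edition, North-Holland, 1990.

\bibitem{jt} A.~Jaffe and C.~H.~Taubes, \emph{Vortices and Monopoles},
Birkh\"auser, 1980.

\bibitem{lut} K.~M.~Luttinger, Lagrangian tori in $\R^4$,
J. Differential Geom. 42 (1995), 220--228.

\bibitem{mor} J.~W.~Morgan, \emph{The Seiberg--Witten Equations and
Applications to the Topology of Smooth Four-Manifolds}, Princeton
University Press, 1996.

\bibitem{nic} L.~I.~Nicolaescu, \emph{Notes on Seiberg--Witten Theory},
American Mathematical Society, 2000.

\bibitem{pps} D.~Parise, A.~Pigati and D.~Stern, Convergence of the
self-dual $U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area
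functional, Comm. Pure Appl. Math. 77 (2024), 670--730.

\bibitem{t94} C.~H.~Taubes, The Seiberg--Witten invariants and
symplectic forms, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{t96} C.~H.~Taubes, SW $\Rightarrow$ Gr: from the
Seiberg--Witten equations to pseudo-holomorphic curves,
J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem{wit} E.~Witten, Monopoles and four-manifolds,
Math. Res. Lett. 1 (1994), 769--796.

\end{thebibliography}

\end{document}
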